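\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\mean}{\mathfrak m}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}
{\Large\bf Isomorphisms of Hilbert $C^*$-modules\\[1mm] and von Neumann algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine when two stable selfdual Hilbert $C^*$-modules with separable preduals, for instance two properly infinite von Neumann algebras, are isomorphic as Banach spaces. This happens exactly when finite models of their coefficient algebras admit uniformly bounded, asymptotically multiplicative maps into amplifications of each other, where one summand may reverse the product. Complete isomorphism is characterized in the same way, without that summand. Consequently, McDuff factors with the weak$^*$ bounded approximation property are classified as Banach spaces by mutual embeddability into ultrapowers, up to opposites. There are also continuum many II$_1$ factors with separable preduals, no two of which are isomorphic as Banach spaces.
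\end{abstract}

\section{Introduction}

The norm of a Hilbert $C^*$-module carries a great deal of algebraic information. Kadison \cite{K} showed that the norm of a $C^*$-algebra determines its Jordan structure. Solel proved the corresponding result for modules.

\begin{theorem}[\cite{S}]
A linear isometry of one full Hilbert $C^*$-module onto another extends to an isometry of the linking algebras. On the second duals, the extension is the direct sum of a $^*$-isomorphism and a $^*$-antiisomorphism. For a $2$-isometry the extension can be taken to be a $^*$-isomorphism.
\end{theorem}

See \cite{HW} for further results of this kind. The question behind Theorem 1.1 is how much of the algebra can be read from the Banach space. We consider it for linear isomorphisms of arbitrary distortion, with no assumption of weak$^*$ continuity.

Isomorphisms lose much more than isometries do. Christensen and Sinclair \cite{CS1} showed that all infinite dimensional injective factors with separable predual are completely isomorphic to $B(\ell_2)$. Arias \cite{A} showed that the free group factors are completely isomorphic to each other. Injectivity is invariant under complete isomorphisms \cite{CS2,P1}, yet Pisier \cite{P2} found that the free group factors are isomorphic to $B(\ell_2)$ as Banach spaces. His argument applies to QWEP algebras with a weak$^*$ positive approximation property. For isomorphisms of preduals see \cite{HRS}. As far as we know, there has been no general criterion for isomorphism, and only finitely many II$_1$ factors with separable predual had been distinguished as Banach spaces.

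Theorem 2.1 gives such a criterion for all stable selfdual modules with separable predual. An isomorphism preserves the multiplication in an asymptotic sense, and conversely this asymptotic structure suffices to build an isomorphism. As in Theorem 1.1, a summand that reverses the product is allowed for Banach spaces and is absent for operator spaces.

For McDuff factors $M,N$ the necessary condition is simple. If $M$ and $N$ are isomorphic as Banach spaces, then $M$ and one of $N,N^{\op}$ embed in each other's tracial ultrapowers. With the weak$^*$ bounded approximation property the converse holds too (Corollary 2.16). Using MIP$^*$=RE we deduce that there are continuum many Banach space types of II$_1$ factors with separable predual (Corollary 2.18). In Section 3 we show that QWEP is a Banach space invariant of separable stable $C^*$-algebras.

The proof has two main steps. Proposition 2.7 splits a bounded retraction into a completely bounded part and a transposed part. It uses an inequality of Haagerup and Pisier \cite{HP}. Proposition 2.8 then produces a homomorphism by averaging. This step borrows the averaging of completely bounded maps from \cite{CS2}, the convexity argument of Popa's intertwining technique \cite{Po}, the use of means on multipliers as in \cite{HK}, and Connes' passage from almost central states to projections \cite{C}. The converse direction follows the lifting idea of \cite{P2}.

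We write $W^s=W\bar\otimes B(\ell_2)$ for a von Neumann algebra $W$. A selfdual module $X$ is a corner of its linking von Neumann algebra, and $X^s$ is defined likewise. Selfdual modules are assumed nonzero and weak$^*$ full. They are called {\it separable} if the linking algebra has separable predual. For a linear map $\alpha$ we put $\alpha^{(l)}=\id_{M_l}\otimes\alpha$, $\|\alpha\|_{(l)}=\|\alpha^{(l)}\|$ and $\|\alpha\|_{(\infty)}=\|\alpha\|_{cb}$. A von Neumann algebra has the {\it W$^*$BAP} if its identity map is the pointwise weak$^*$ limit of a bounded net of normal finite rank maps. It has the {\it W$^*$CBAP} if the net can be chosen bounded in the cb norm. We fix a free ultrafilter $\omega$ on $\mathbb N$.

\medskip\noindent{\bf Definitions}

\noindent(1) A {\it tracial algebra} is a von Neumann algebra $M$ with separable predual and a fixed faithful normal tracial state $\tau$. We put $\|x\|_2=\tau(x^*x)^{1/2}$.

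\smallskip\noindent(2) Let $N$ be a von Neumann algebra with a faithful normal semifinite trace. An {\it amplification} of $N$ is an algebra $pM_n(N)p$, where $p\neq0$ is a projection of finite trace. It carries the normalized trace, again written $\tau$.

\smallskip\noindent(3) Let $F\subset M$ be finite and $\varepsilon>0$. An {\it $(F,\varepsilon)$-homomorphism over $N$} is a bounded linear map $\alpha$ from $M$ to an amplification of $N$ such that, for $x,y\in F$,
$$
\|\alpha(xy)-\alpha(x)\alpha(y)\|_2<\varepsilon,\quad
\|\alpha(x^*)-\alpha(x)^*\|_2<\varepsilon,\quad
|\tau(\alpha(x))-\tau(x)|<\varepsilon .
$$

\noindent(4) We write $M\prec_b N$ if there is a constant $C$ such that, for all $F$, $\varepsilon$ and $l\in\mathbb N$, there is a normal $(F,\varepsilon)$-homomorphism $\alpha$ over $N$ with $\|\alpha\|_{(l)}\le C$. We write $M\prec_{cb}N$ if this holds with $l=\infty$. We write $M\prec N$ if $M$ has a trace preserving embedding into a tracial ultraproduct of amplifications of $N$. Clearly
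$$M\prec_{cb}N\ \Longrightarrow\ M\prec_bN\ \Longrightarrow\ M\prec N.$$

\noindent(5) Let $c(W)$ be the continuous core of $W$, that is, its crossed product by a modular group. A {\it model} for $W$, or for a selfdual module over $W$, is a tracial algebra $M$ such that $M^s$ is $^*$-isomorphic to $W^s$ or to $c(W)^s$.

\medskip
Since $c(W)$ is semifinite, every $W$ with separable predual has a model. A tracial algebra is a model for itself.

\section{Isomorphisms of selfdual modules}

This section is devoted to the following result and its consequences.

\begin{theorem}
Let $X,Y$ be separable selfdual Hilbert $C^*$-modules over von Neumann algebras, with models $M,N$.
\begin{description}
\item[(1)] $X^s$ is isomorphic to a complemented subspace of $Y^s$ if and only if $M\prec_bN\oplus N^{\op}$. The Banach spaces $X^s$ and $Y^s$ are isomorphic if and only if
$$M\prec_bN\oplus N^{\op}\quad\text{and}\quad N\prec_bM\oplus M^{\op}.$$
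\item[(2)] $X^s$ is completely isomorphic to a completely complemented subspace of $Y^s$ if and only if $M\prec_{cb}N$. They are completely isomorphic if and only if $M\prec_{cb}N$ and $N\prec_{cb}M$.
\item[(3)] Let $Q$ be a tracial algebra. If $M^s$ has the W$^*$BAP, then $M\prec_bQ$ is equivalent to $M\prec Q$. If $M$ has the W$^*$CBAP, then $M\prec_{cb}Q$ holds if and only if $M\prec Q$ through an embedding whose restriction to every finite dimensional subspace lifts to a complete contraction into the product of the amplifications.
\end{description}
\end{theorem}

The proof is completed after Lemma 2.15. We begin with two reductions.

\begin{lemma}
Let $W$ be a von Neumann algebra.
\begin{description}
\item[(1)] If a Banach space $E$ and $W^s$ are isomorphic to complemented subspaces of each other, then they are isomorphic. The same is true for operator spaces and completely bounded maps.
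\item[(2)] $W^s$ is completely isomorphic to $c(W)^s$. If $M$ is a model for a separable selfdual module $X$, then $X^s$ is completely isomorphic to $M^s$.
\end{description}
\end{lemma}

\begin{proof}
(1) The algebra $\ell_\infty(W^s)$ sits in $W^s$ as a block diagonal, and $W^s$ is a summand of $\ell_\infty(W^s)$. Pe\l czy\'nski's decomposition method gives $W^s\cong\ell_\infty(W^s)$. A second application gives $E\cong W^s$. The method works in both categories.

(2) The core is the fixed point algebra of an action of $\mathbb R$ on $W\bar\otimes B(L^2(\mathbb R))$. By Takesaki duality \cite{T}, $W^s$ is in the same way a fixed point algebra in $c(W)^s$. An invariant mean on $\mathbb R$ gives conditional expectations in both cases. They extend entrywise to infinite matrices, so (1) applies.

Finally, write $X=pL(1-p)$, where $L$ is the linking algebra and $W=(1-p)L(1-p)$. The projections $p\otimes1$ and $(1-p)\otimes1$ of $L^s$ are properly infinite and $\sigma$-finite, with central support $1$. They are therefore equivalent, and $X^s$ is completely isometric to $W^s$.
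\end{proof}

\begin{lemma}
Let $M,Q$ be von Neumann algebras with separable preduals, and let $a_j:M\to Q$ be countably many bounded maps. There are projections $f_n\uparrow1$ in $M$ such that all the maps $x\mapsto a_j(f_nxf_n)$ are normal.
\end{lemma}

\begin{proof}
Let $\varphi$ run over a countable dense subset of $Q_*$. The singular parts of the functionals $\varphi\circ a_j$ are linear combinations of countably many singular states $\sigma_i$. The state $\sigma=\sum2^{-i}\sigma_i$ is singular. Hence every nonzero projection majorizes a nonzero projection annihilated by $\sigma$ \cite[III.3.8]{T}. Take for $f_n$ the partial sums of a maximal orthogonal family of such projections.
\end{proof}

We now turn to the passage from bounded to completely bounded maps. Let $Q$ be a von Neumann algebra. For $z=[z_{ij}]\in M_n(Q)$ put $z^t=[z_{ji}]$, $\Tr z=\sum z_{ii}\in Q$, and
$$
\tn z=\max\bigl\{\|z\|,\ \|z^t\|,\ \|\Tr zz^*\|^{1/2},\ \|\Tr z^*z\|^{1/2}\bigr\}.
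$$
Note that $\tn{z^t}=\tn z$. The symbol $\E$ denotes the average over independent signs.

The noncommutative Khintchine inequality \cite{LP} has the following dual form. There is an absolute constant $K_1$ such that, for $x_1,\dots,x_n$ in a von Neumann algebra, there is a function $f$ on $\{\pm1\}^n$ with values in that algebra satisfying
$$
\E\,s_if(s)=x_i,\qquad
\|f(s)\|\le K_1\max\Bigl\{\Bigl\|\sum x_i^*x_i\Bigr\|^{1/2},\Bigl\|\sum x_ix_i^*\Bigr\|^{1/2}\Bigr\}.
$$
The next lemma is the two variable version, due to Haagerup and Pisier \cite{HP}. Put $K=2K_1^2$.

\begin{lemma}
For $z\in M_n(Q)$ there is $f:\{\pm1\}^n\times\{\pm1\}^n\to Q$ with $\E\,s_it_jf(s,t)=z_{ij}$ and $\|f(s,t)\|\le K\tn z$.
\end{lemma}

\begin{proof}
Let $\lambda_j$ be the free generators of $L(\mathbb F_n)$. By \cite{HP}, the norm of $\sum c_j\otimes\lambda_j$ is at most twice the maximum of the row and column norms of $(c_j)$. Apply this with row and column matrices as the coefficients $c_j$. It shows that the elements $y_i=\sum_jz_{ij}\otimes\lambda_j$ have row and column norms at most $2\tn z$.

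Choose $y(s)\in Q\bar\otimes L(\mathbb F_n)$ with $\E\,s_iy(s)=y_i$ and $\|y(s)\|\le2K_1\tn z$. For fixed $s$, the coefficients $(\id\otimes\tau)(y(s)\lambda_j^*)$ have row and column norms at most $\|y(s)\|$. A second use of the Khintchine inequality gives $f(s,\cdot)$.
\end{proof}

\begin{lemma}
Let $p\in M_n(Q)$ be a projection and let $z=pzp$. Then $\|z^t\|\le\|\Tr p\|\,\|z\|$. Both $\Tr zz^*$ and $\Tr z^*z$ have norm at most $\|\Tr p\|\,\|z\|^2$.
\end{lemma}

\begin{proof}
For vectors $u=(u_j)$ and $v=(v_i)$ we have
$$\langle z^tu,v\rangle=\sum_{i,j}\langle z\,p(e_i\otimes u_j),\,p(e_j\otimes v_i)\rangle .$$
Also $\sum_{i,j}\|p(e_i\otimes u_j)\|^2=\sum_j\langle(\Tr p)u_j,u_j\rangle$. The first assertion follows by the Cauchy--Schwarz inequality. The second follows from $zz^*,z^*z\le\|z\|^2p$.
\end{proof}

Let $M$ be a tracial algebra, and let $a:M^s\to Q$ and $b:Q\to M^s$ be bounded maps with $ba=\id$. Define $A_m:M\to M_m(Q)$ and $B_m:M_m(Q)\to M$ by
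$$
A_m(x)=\frac1m\,[a(x\otimes e_{ij})]_{i,j\le m},\qquad
B_m(z)=\frac1m\sum_{i,j\le m}b(z_{ij})_{ij}.
$$
Then $B_mA_m=\id$.

\begin{lemma}
Put $c=1+k/\sqrt m$.
\begin{description}
\item[(1)] For $x\in M$ and $z=A_m(x)$, both $\Tr zz^*$ and $\Tr z^*z$ have norm at most $\|a\|^2\|x\|^2/m$.
\item[(2)] For $x\in M_k(M)$ and $z=A_m^{(k)}(x)\in M_{km}(Q)$, both $z$ and $z^t$ have norm at most $c\|a\|\|x\|$.
\item[(3)] For $z\in M_{km}(Q)$ we have $\|B_m^{(k)}(z)\|\le cK\|b\|\tn z$.
\end{description}
\end{lemma}

\begin{proof}
(1) Integration over the unitary group $U(m)$ gives
$$\int a(x\otimes u)^*a(x\otimes u)\,du=m\Tr z^*z,$$
and similarly for the other order.

(2) Let $S=[s_{ri}]$ and $T=[t_{uj}]$ be independent $k\times m$ matrices of random signs. Estimating $SS^*-m$ in the Hilbert--Schmidt norm gives $\E\|S\|^2\le m+k\sqrt m=cm$. The element $S^*xT$ of $M_m(M)\subset M^s$ satisfies
$$a(S^*xT)=m\sum s_{ri}t_{uj}z_{ri,uj}.$$
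For vectors $\xi=(\xi_{uj})$ and $\eta=(\eta_{ri})$ put $\xi(T)=\sum t_{uj}\xi_{uj}$ and $\eta(S)=\sum s_{ri}\eta_{ri}$. Then
\begin{align*}
m|\langle z\xi,\eta\rangle|&=|\E\langle a(S^*xT)\xi(T),\eta(S)\rangle|\\
&\le\|a\|\|x\|\ \E\bigl(\|T\|\|\xi(T)\|\bigr)\,\E\bigl(\|S\|\|\eta(S)\|\bigr)
\le cm\|a\|\|x\|\|\xi\|\|\eta\|.
\end{align*}
Using $\xi(S)$ and $\eta(T)$ instead gives the bound for $z^t$.

(3) Choose $f(S,T)$ for $z$ by Lemma 2.4. Let $y(S,T)$ be the upper left $m\times m$ corner of $b(f(S,T))$. Then $mB_m^{(k)}(z)=\E\,Sy(S,T)T^*$, and $\E\|S\|\|T\|\le cm$.
\end{proof}

\begin{proposition}
Suppose that $M^s$ is isomorphic to a complemented subspace of $Q$. Then there are a product $\cN$ of algebras of the form $M_m(Q)\oplus M_m(Q)^{\op}$, a completely bounded map $\beta:\cN\to M$, and maps $\alpha_l:M\to\cN$ for $l\in\mathbb N$, such that
$$\beta\alpha_l=\id\quad\text{and}\quad\sup_l\|\alpha_l\|_{(l)}<\infty .$$
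If $Q$ has separable predual, the maps $\alpha_l$ can be chosen normal, after replacing $Q$ by $\ell_\infty(Q)$.
\end{proposition}

\begin{proof}
Take $a,b$ as above. Let $F$ be a subset of the unit ball of $M$ with $n$ elements, and put $m=n^4$. Set
$$h=\sum_{x\in F}\bigl(A_m(x)A_m(x)^*+A_m(x)^*A_m(x)\bigr),\qquad p=1_{(n^{-2},\infty)}(h).$$
Define $q$ in the same way from the elements $A_m(x)^t$. Since $p\le n^2h$, Lemma 2.6(1) gives, for $x\in F$,
\begin{equation}\label{cut}
\|\Tr p\|\le2\|a\|^2/n,\qquad \|A_m(x)-pA_m(x)p\|\le2/n.
\end{equation}
The same bounds hold for $q$ and $A_m(x)^t$.

Let $\cN_F=M_m(Q)\oplus M_m(Q)^{\op}$ and define
$$
\alpha_F(x)=\bigl(A_m(x),A_m(x)^t\bigr),\qquad
\beta_F(y,w)=B_m\bigl(pyp+(qwq)^t\bigr).
$$
A matrix $[w_{ru}]$ over an opposite algebra has the norm of $[w_{ur}]$ over the original algebra. Hence Lemma 2.6(2) gives $\|\alpha_F\|_{(k)}\le(1+k/n^2)\|a\|$.

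Suppose that $n\ge2k\|a\|^2$. Then $\|\Tr(1_k\otimes p)\|\le1$, and Lemma 2.5 gives $\tn{[py_{ru}p]}\le\|[y_{ru}]\|$ for $k\times k$ matrices. The transpose in $M_{km}(Q)$ of $[(qw_{ru}q)^t]$ is $[qw_{ur}q]$. So also $\tn{[(qw_{ru}q)^t]}\le\|[w_{ur}]\|$. By Lemma 2.6(3),
$$\|\beta_F\|_{(k)}\le2(1+k/n^2)K\|b\|.$$

For $x\in F$ we have $x-\beta_F\alpha_F(x)=B_m(r)$, where
$$r=A_m(x)-pA_m(x)p-(qA_m(x)^tq)^t.$$
By (\ref{cut}) and Lemma 2.5, $\|r\|$ and $\|r^t\|$ tend to $0$ as $n\to\infty$. The other two norms in the definition of $\tn\cdot$ tend to $0$ on each of the three terms of $r$, by Lemmas 2.5 and 2.6(1). Thus $\|x-\beta_F\alpha_F(x)\|\to0$.

Put $\cN=\prod_F\cN_F$. Let $\beta((y_F))$ be the weak$^*$ limit of $\beta_F(y_F)$ along a cofinal ultrafilter on the directed set of all $F$. Then $\|\beta\|_{cb}\le2K\|b\|$. Let $\alpha_l$ have coordinates $\alpha_F$ when $|F|\ge l$, and $0$ otherwise. Then $\beta\alpha_l=\id$ and $\|\alpha_l\|_{(l)}\le2\|a\|$.

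If $Q$ has separable predual, first apply Lemma 2.3 to the maps $a(\,\cdot\otimes e_{ij})$. Replace $a$ by $y\mapsto\bigl(a((f_n\otimes1)y(f_n\otimes1))\bigr)_n$ and $b$ by $(y_n)\mapsto\lim_\omega b(y_n)$. We still have $ba=\id$, and every $A_m$ is now normal.
\end{proof}

The second step recovers the multiplication. To treat both categories together, let $\Lambda$ be either $\mathbb N$ or $\{\infty\}$.

\begin{proposition}
Let $M$ be a tracial algebra, let $N$ have a faithful normal semifinite trace, and let $\cN=\ell_\infty(I,N^s)$ for a set $I$. Let $\beta:\cN\to M$ be a complete contraction. Suppose that for each $l\in\Lambda$ it has a linear right inverse $\alpha_l$ with $\|\alpha_l\|_{(l)}\le C$. Then for all $F$, $\varepsilon$ and $l\in\Lambda$ there is an $(F,\varepsilon)$-homomorphism $\alpha$ over $N$ with $\|\alpha\|_{(l)}\le2C$. If the maps $\alpha_l$ are normal, then $\alpha$ can be chosen normal.
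\end{proposition}

Lemmas 2.9--2.14 use these hypotheses. In the normal case, all maps from $M$ to $\cN$ are understood to be normal. The constructions below preserve this property.

\begin{lemma}
We may assume that $\beta$ is unital and completely positive.
\end{lemma}

\begin{proof}
Let $z_t$ be the largest central projection of $M$ with $\|z_t\beta\|_{cb}\le t$. This family is increasing and right continuous. It has $z_1=1$, and $z_t=0$ for $t<1/C$. It is thus the spectral resolution of an invertible central element $0\le d\le1$, and $\|z\beta\|_{cb}=\|zd\|$ for every central projection $z$. Replace $\beta$ by $d^{-1}\beta$ and $\alpha_l$ by $\alpha_l(d\,\cdot)$. Approximating $d$ by step functions, we see that now $\|z\beta\|_{cb}=1$ for every central projection $z\neq0$.

Let $\cS$ consist of all elements $r\beta^{(n)}(w)c$, where $n\in\mathbb N$ and $r\in M_{1,n}(M)$, $c\in M_{n,1}(M)$, $w\in M_n(\cN)$ are contractions. Fix $0<t<1$ and a nonzero projection $e_0\in M$ with central support $z$. Choose a contraction $w$ such that $y=z\beta^{(n)}(w)$ has norm greater than $t$. Put $P=1_{(t,\infty)}(|y|)$. By comparison of projections there is a nonzero partial isometry $c\in M_{n,1}(M)$ with $cc^*\le P$ and $e=c^*c\le e_0$. The row $r=tc^*|y|^{-2}Py^*$ is a contraction, and $r\beta^{(n)}(w)c=te$.

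It follows that a maximal orthogonal family of projections $e$ with $te\in\cS$ has sum $1$. If $e$ is a finite sum from the family, then $te\in\cS$, as one sees by taking the direct sum of the matrices $w$. So there is a sequence $r_k\beta^{(n_k)}(w_k)c_k$ in $\cS$ converging strongly to $1$.

By adding an entry to $r_k$ and $c_k$ and a zero block to $w_k$, we may assume that $r_kr_k^*=c_k^*c_k=1$. By dilating $w_k$ and adding zeros to $r_k$ and $c_k$, we may also assume that $w_k$ is unitary. On $\prod_kM_{n_k}(\cN)\cong\ell_\infty(I\times\mathbb N,N^s)$ define
$$\beta'((y_k))=\lim_\omega r_k\beta^{(n_k)}(w_ky_k)c_k .$$
This is a unital complete contraction, so it is completely positive. The map
$$x\longmapsto\bigl(w_k^*\,\alpha_{ln_k}^{(n_k)}(r_k^*xc_k^*)\bigr)_k$$
is a right inverse of $\beta'$ with $\|\cdot\|_{(l)}\le C$.
\end{proof}

The Stinespring construction now gives a Hilbert space $H=\cN\otimes_\beta L^2(M)$. It carries a unital representation $\pi$ of $\cN$ and a commuting normal right action of $M$. It contains a unit vector $\xi$ with
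$$\langle\pi(y)\xi x,\xi\rangle=\tau(\beta(y)x),\qquad y\in\cN,\ x\in M.$$
The representation $\pi$ need not be normal. Put $\cP=\pi(\cN)''$. The separable space $\xi M$ is cyclic for $\cP$, so $\cP'$ is $\sigma$-finite. Since $\cP$ is properly infinite, every positive normal functional on $\cP'$ is a vector functional.

Let $\cK$ be the intersection, over $l\in\Lambda$, of the pointwise weak$^*$ closures of the sets
$$\{\pi\circ\alpha:\ \alpha:M\to\cN,\ \|\alpha\|_{(l)}\le C\}.$$
It is a compact convex set of maps from $M$ to $\cP$, each of cb norm at most $C$. By Kaplansky's density theorem, $A\in\cK$ implies
\begin{equation}\label{stable}
\bigl(x\mapsto Y_1A^{(n)}(c\,x\,r)Y_2\bigr)\in\cK
\end{equation}
for contractions $c\in M_{n,1}(M)$, $r\in M_{1,n}(M)$, $Y_1\in M_{1,n}(\cP)$ and $Y_2\in M_{n,1}(\cP)$. Let $A_0\in\cK$ be a cluster point of the maps $\pi\alpha_l$; when $\Lambda=\{\infty\}$, take $A_0=\pi\alpha_\infty$. Write $G$ for the unitary group of $M$, regarded as a discrete group. Then
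\begin{equation}\label{corr}
\langle A_0(g)\xi,\xi g\rangle=1,\qquad g\in G.
\end{equation}

The group $G$ need not be amenable. However, its weakly almost periodic functions form a $C^*$-algebra with a unique two-sided invariant mean $\mean$ \cite{G}.

\begin{lemma}
If $A:M\to\cP$ is completely bounded and $\zeta,\zeta'\in H$, then the function $g\mapsto\langle A(g)\zeta,\zeta'g\rangle$ is weakly almost periodic.
\end{lemma}

\begin{proof}
Write $A=V^*\sigma(\cdot)W$, where $\sigma$ is a $^*$-representation. Since $\cP$ commutes with the right action,
$$\langle A(gh)\zeta,\zeta'gh\rangle=\langle\sigma(h)W(\zeta h^*),\ \sigma(g)^*V(\zeta'g)\rangle .$$
This is the inner product of two bounded families of vectors, one indexed by $h$ and the other by $g$. Grothendieck's double limit criterion applies.
\end{proof}

We can therefore define an operator $[A]$ on $H$, of norm at most $\|A\|$, by
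$$\langle[A]\zeta,\zeta'\rangle=\mean_g\langle A(g)\zeta,\zeta'g\rangle .$$
Call a vector $\eta\in H$ {\it balanced} if $\eta$ and $\eta g$ define the same functional on $\cP'$ for every $g\in G$.

\begin{lemma}
Let $\eta$ be balanced and let $q\in\cP$ be the projection onto $\overline{\cP'\eta}$. There is a unital $^*$-homomorphism $\theta:M\to q\cP q$ with $\theta(x)\eta=\eta x$.
\end{lemma}

\begin{proof}
For $g\in G$, the formula $T\eta\mapsto T(\eta g)$, $T\in\cP'$, defines a unitary on $qH$ commuting with $\cP'$. Since $G$ spans $M$, the formula $\theta(x)T\eta=T(\eta x)$ defines a linear map into $q\cP q$. We have $\theta(x)\theta(y)\eta=(\theta(x)\eta)y=\eta xy$, so $\theta$ is multiplicative. It takes unitaries to unitaries, so it preserves adjoints.
\end{proof}

\begin{lemma}
There are a balanced vector $\eta$ and $Y\in\cP$ such that $\|Y\eta\|\le1$ and $|\langle[A_0]Y\eta,Y\eta\rangle|>1/2$.
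\end{lemma}

\begin{proof}
The right action of $G$ lies in $\cP'$, so $G$ acts on $\cP'$ by conjugation. As $\cP'$ is $\sigma$-finite, it has an invariant positive normal functional with largest possible support $e$, where for the moment we allow $e=0$. This functional is given by a balanced vector $\eta$, and $eH=\overline{\cP\eta}$. The projection $e$ commutes with $\cP$ and with the right action. Hence it commutes with $[A_0]$.

Let $\zeta\in(1-e)H$ be a unit vector. Let $\varphi_g$ be the state of $\cP'$ given by $\zeta g$. Let $h_g$ be its representing vector in the positive cone of the standard form of $\cP'$. The element of least norm in the closed convex hull of the vectors $h_g$ is positive, invariant and supported under $1-e$. By the choice of $e$ it is zero. Consequently $\mean_g\langle h_1,h_g\rangle=0$.

The Powers--St\o rmer inequality gives $2-2\langle h_1,h_g\rangle\le\|\varphi_1-\varphi_g\|$. Thus the support $P\in\cP'$ of the positive part of $\varphi_1-\varphi_g$ satisfies
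$$\|(1-P)\zeta\|^2+\|P(\zeta g)\|^2\le\langle h_1,h_g\rangle .$$
Since $P$ commutes with $A_0(g)$, we obtain
$$|\langle A_0(g)\zeta,\zeta g\rangle|^2\le2C^2\langle h_1,h_g\rangle .$$
Taking means shows that $\langle[A_0]\zeta,\zeta\rangle=0$. Together with (\ref{corr}), this gives $\langle[A_0]e\xi,e\xi\rangle=1$. Now approximate $e\xi$ by a vector $Y\eta$ of norm at most $1$.
\end{proof}

\begin{lemma}
There are a $^*$-homomorphism $\theta_0:M\to\cP$ belonging to $2\cK$, a unit vector $\eta_0$, and a central projection $z\neq0$ of $M$, such that
$$\theta_0(x)\eta_0=\eta_0x,\qquad\langle\eta_0x,\eta_0\rangle=\tau(zx)/\tau(z),\qquad x\in M.$$
\end{lemma}

\begin{proof}
Take $\eta,Y$ from Lemma 2.12 and $q,\theta$ from Lemma 2.11. We may assume that $Y=Yq$. Put $\mathcal R=\theta(M)'\cap q\cP q$.

For every $Z\in q\cP q$, some sequence of convex combinations of the conjugates $\theta(g)^*Z\theta(g)$ converges strongly to an element of $\mathcal R$. To see this, apply the mean ergodic theorem to the unitaries $\zeta\mapsto\theta(g)^*\zeta g$ of $qH$. They take $Z\eta$ to $\theta(g)^*Z\theta(g)\eta$, and $\eta$ is cyclic for $\cP'$ on $qH$.

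Let $D_k\to D\in\mathcal R$ be such a sequence for $Y^*Y$. Put $\eta_1=D^{1/2}\eta$. Then $\|\eta_1\|=\|Y\eta\|\le1$ and $\theta(x)\eta_1=\eta_1x$. Fix $k$ and write $D_k=\sum\lambda_j\theta(u_j)^*Y^*Y\theta(u_j)$. Let $VD_k^{1/2}$ be the polar decomposition of the column $(\sqrt{\lambda_j}\,Y\theta(u_j))_j$. By (\ref{stable}), the map
$$A(x)=V^*\bigl[\sqrt{\lambda_i\lambda_j}\,A_0(u_ixu_j^*)\bigr]_{i,j}V$$
belongs to $\cK$. Its values lie in $q\cP q$, and
$$
\langle A(g)D_k^{1/2}\eta,\,D_k^{1/2}\eta\,g\rangle
=\sum_{i,j}\lambda_i\lambda_j\langle A_0(u_igu_j^*)Y\eta,\,Y\eta\,u_igu_j^*\rangle .
$$
By invariance of $\mean$, the mean of this function is $\langle[A_0]Y\eta,Y\eta\rangle$. Since $\|[A]\|\le C$ for every $k$, a large $k$ gives $|\langle[A]\eta_1,\eta_1\rangle|>1/2$.

For $x\in M$ and $Z\in q\cP q$, the function
$$g\longmapsto\langle\theta(g)^*A(gx)Z\eta,\eta\rangle=\langle A(gx)Z\eta,\eta g\rangle$$
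is weakly almost periodic, by Lemma 2.10. The functionals $\langle\,\cdot\,Z\eta,\eta\rangle$ are norm dense in the predual of $q\cP q$, because $\eta$ is separating for that algebra. So we can define, in the weak$^*$ sense,
$$\bar A(x)=\mean_g\,\theta(g)^*A(gx).$$
A mean is a limit of finite convex combinations of evaluations, so $\bar A\in\cK$. Right invariance of $\mean$ gives $\bar A(u)=\theta(u)Z_0$ for $u\in G$, where $Z_0=\bar A(1)$. Thus $\theta(\cdot)Z_0\in\cK$. Moreover $\langle Z_0\eta_1,\eta_1\rangle=\langle[A]\eta_1,\eta_1\rangle$.

Both properties persist when $Z_0$ is replaced by $\theta(g)^*Z_0\theta(g)$, since this replaces $\bar A$ by $\bar A(\,\cdot\,g^*)\theta(g)$. Averaging once more, we find $Z_1\in\mathcal R$ with $\theta(\cdot)Z_1\in\cK$ and $\|Z_1\|>1/2$. The nonzero projection $f=1_{(1/2,\infty)}(|Z_1^*|)\in\mathcal R$ equals $2Z_1Z_2$ for a contraction $Z_2\in\mathcal R$. Hence $\theta_0=\theta(\cdot)f$ belongs to $2\cK$.

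The vector $f\eta$ is nonzero and satisfies $\theta_0(x)f\eta=f\eta x$. It follows that $x\mapsto\langle f\eta x,f\eta\rangle$ is a normal trace on $M$. Write it as $\tau(d\,\cdot)$, with $d$ affiliated with the center. Choose a nonzero central projection $z$ on which $d$ is bounded below. Then $\eta_0=\tau(z)^{-1/2}f\eta\,zd^{-1/2}$ has the required properties.
\end{proof}

\begin{lemma}
The conclusion of Proposition 2.8 holds for $Mz$ with its normalized trace.
\end{lemma}

\begin{proof}
To simplify the notation, restrict to $Mz$ and assume that $z=1$. Fix $l\in\Lambda$. By convexity there is a net of maps $\gamma_i:M\to\cN$ with $\|\gamma_i\|_{(l)}\le2C$ such that $\pi\gamma_i\to\theta_0$ pointwise in the strong$^*$ topology. Let $\psi=\langle\pi(\cdot)\eta_0,\eta_0\rangle$. For $Z\in\cP$,
$$\langle\theta_0(x)Z\eta_0,\eta_0\rangle=\langle Z\eta_0x,\eta_0\rangle=\langle Z\theta_0(x)\eta_0,\eta_0\rangle .$$
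Hence, with $\psi_i=\psi$, we have for all $x,y\in M$
\begin{equation}\label{asym}
\begin{gathered}
\|[\gamma_i(x),\psi_i]\|\to0,\qquad\psi_i(\gamma_i(x))\to\tau(x),\\
\psi_i\bigl(|\gamma_i(xy)-\gamma_i(x)\gamma_i(y)|^2+|\gamma_i(x^*)-\gamma_i(x)^*|^2\bigr)\to0.
\end{gathered}
\end{equation}

After reindexing, (\ref{asym}) also holds with normal states $\psi_i$, by Day's convexity argument. Indeed, fix $i$ and finitely many $x,y$, and approximate $\psi$ weak$^*$ by a net of normal states. The tuples of commutators lie in a finite sum of copies of $\cN_*$, and they converge weak$^*$ in its second dual. If the limit has norm less than $\varepsilon$, the Hahn--Banach theorem gives convex combinations of norm less than $\varepsilon$ in every tail. The remaining conditions are affine and weak$^*$ continuous in the state.

Regard $\cN$ as block diagonal in $N\bar\otimes B(\ell_2(I\times\mathbb N))$, with the natural trace. After a small perturbation, the density $h$ of $\psi_i$ lies in some $M_n(N)$ and has finite spectrum contained in $\delta\mathbb Z$, for some $\delta>0$. Write $h=\delta\sum_{j=1}^me_j$, where $e_j=1_{[j\delta,\infty)}(h)$. Put $p=\bigoplus e_j$ and define
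$$\kappa_i:\cN\to pM_{nm}(N)p,\qquad\kappa_i(y)=\bigoplus_je_jye_j .$$
This map is normal, unital and completely positive, and $\tau\circ\kappa_i=\psi_i$. In particular $\|\kappa_i(y)\|_2^2\le\psi_i(|y|^2)$. Put $\Delta_i(y)^2=\delta\sum_j\|[y,e_j]\|^2_{L^2(\cN)}$. Then
$$\|\kappa_i(y'y)-\kappa_i(y')\kappa_i(y)\|_2\le\|y'\|\Delta_i(y).$$

For a unitary $u$, Connes' inequality \cite[Lemma 1.2.6]{C} and the Powers--St\o rmer inequality give
\begin{align*}
\Delta_i(u)^2&=\int_0^\infty\|1_{(t,\infty)}(uhu^*)-1_{(t,\infty)}(h)\|^2_{L^2(\cN)}\,dt\\
&\le2\|uh^{1/2}u^*-h^{1/2}\|_{L^2(\cN)}\le2\|[u,\psi_i]\|^{1/2}.
\end{align*}
The bounded families $(y_i)$ with $\|[y_i,\psi_i]\|\to0$ form a unital $C^*$-algebra, which is spanned by its unitaries. Therefore $\Delta_i(\gamma_i(x))\to0$ for every $x\in M$. By (\ref{asym}), $\kappa_i\gamma_i$ is an $(F,\varepsilon)$-homomorphism for large $i$.
\end{proof}

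\begin{proof}[Proof of Proposition 2.8]
The hypotheses pass to central summands of $M$. By Lemmas 2.9--2.14 and maximality, there is a central partition of unity $(z_j)$ such that the conclusion holds for each $Mz_j$, with the same bound $2C$. Take finitely many $z_j$ of total trace close to $1$. Form the direct sum of the corresponding maps, repeating each so that its share of the normalized trace is close to $\tau(z_j)$.
\end{proof}

We now go in the opposite direction.

\begin{lemma}
Let $M,N$ be tracial algebras. If $M\prec_bN$, then $M^s$ is isomorphic to a complemented subspace of $N^s$. If $M\prec_{cb}N$, the same holds with completely bounded maps.
\end{lemma}

\begin{proof}
Fix $l\in\Lambda$. Take normal $(F,\varepsilon)$-homomorphisms $\gamma_{F,\varepsilon}$ with $\|\gamma_{F,\varepsilon}\|_{(l)}\le C$. For each $y\in M$, the normal functionals
$$x\longmapsto\tau\bigl(\gamma_{F,\varepsilon}(x)\gamma_{F,\varepsilon}(y)\bigr)-\tau(xy)$$
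tend to $0$ weakly in $M_*$. Direct sums with suitable multiplicities approximate any convex combination of them.

Let $M_0$ be a countable, weakly dense, unital $^*$-subalgebra of $M$ over $\mathbb Q+i\mathbb Q$. By Mazur's theorem there is a sequence of maps $\gamma_k:M\to N_k$ into amplifications of $N$, with $\|\gamma_k\|_{(l)}\le C$, such that the three errors in Definition (3) tend to $0$ on $M_0$ and
\begin{equation}\label{pair}
\tau(\gamma_k(x)\gamma_k(y))\to\tau(xy)\qquad\text{for all }x\in M,\ y\in M_0 .
\end{equation}
The map $y\mapsto(\gamma_k(y))$ on $M_0$ extends to a trace preserving embedding $\theta$ of $M$ into the ultraproduct $\prod_\omega N_k$. Put $P_l=\prod_kN_k$ and $a_l=(\gamma_k):M\to P_l$. Let $b_l:P_l\to M$ be the composition of the quotient map, the trace preserving expectation onto $\theta(M)$, and $\theta^{-1}$. This is a complete contraction, and (\ref{pair}) says that $b_la_l=\id$.

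In the completely bounded case, use $P_\infty,a_\infty,b_\infty$ for every $l\in\mathbb N$. For $x\in M^s$ let $x_l$ be its upper left $l\times l$ corner. The maps
$$x\longmapsto\bigl(a_l^{(l)}(x_l)\bigr)_l,\qquad(y_l)\longmapsto\lim_\omega b_l^{(l)}(y_l)$$
factor the identity of $M^s$ through $\prod_lM_l(P_l)$. They are bounded, respectively completely bounded. This last algebra is a countable product of amplifications of $N$, so it is completely contractively complemented in $N^s$.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
By Lemma 2.2 we may take $X=M$ and $Y=N$, and in (1) and (2) it is enough to prove the first assertions.

(1) Suppose that $M^s$ is isomorphic to a complemented subspace of $N^s$. Apply Proposition 2.7 with $Q=N^s$. The resulting algebra $\cN$ is a product of copies of $(N\oplus N^{\op})^s$. After rescaling $\beta$, Proposition 2.8 gives $M\prec_bN\oplus N^{\op}$. The converse follows from Lemma 2.15, because $(N\oplus N^{\op})^s$ is isometric to $N^s\oplus N^s$, which is complemented in $N^s$.

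(2) Restricting to a corner, we get completely bounded maps $a:M\to N^s$ and $b:N^s\to M$ with $ba=\id$. Take $f_n$ from Lemma 2.3. The map $x\mapsto(a(f_nxf_n))_n$ is a normal right inverse of $(y_n)\mapsto\lim_\omega b(y_n)$. Proposition 2.8 gives $M\prec_{cb}N$. The converse is Lemma 2.15.

(3) Suppose that $M^s$ has the W$^*$BAP with constant $C$. Compress the approximating maps to $M_l(M)$, and average them over left and right multiplication by $U(l)$. The results have the form $\varphi^{(l)}$, where $\varphi:M\to M$ is normal of finite rank and $\|\varphi\|_{(l)}\le C$. After taking convex combinations, $\varphi\to\id$ pointwise in $\|\cdot\|_2$.

Let $\theta$ be an embedding witnessing $M\prec Q$. Let $J$ be the kernel of the quotient map onto the ultraproduct, and let $(e_\mu)$ be an approximate unit of $J$. Choose any linear lifting of $\theta$ on the finite dimensional space $\varphi(M)$, and multiply it by $1-e_\mu$. The unit sphere of $M_l(\varphi(M))$ is compact. So for large $\mu$ we obtain a lifting $(\sigma_i)$ with $\|\sigma_i\|_{(l)}\le2$. For suitable $\varphi$ and $i$, the map $\sigma_i\varphi$ is a normal $(F,\varepsilon)$-homomorphism. Thus $M\prec_bQ$.

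With the W$^*$CBAP and completely contractive local liftings, the same compositions give $M\prec_{cb}Q$. Conversely, if $M\prec_{cb}Q$, then the resulting embedding $\theta$ has a completely bounded lifting. Let $D$ be the preimage of $\theta(M)$ in the product. The sequence $0\to J\to D\to M\to0$ has a completely bounded section, so it stays exact after taking minimal tensor products with $B(\ell_2)$. By \cite[Theorem 3.2]{EH}, this exactness is equivalent to the existence of unital completely positive liftings on all finite dimensional operator systems in $M$.
\end{proof}

Recall that a II$_1$ factor $M$ is {\it McDuff} if $M\cong M\bar\otimes R$, where $R$ is the hyperfinite II$_1$ factor. For such factors no stabilization is needed.

\begin{corollary}
Let $X,Y$ be separable selfdual modules over McDuff factors $M,N$; for instance $X=M$ and $Y=N$.
\begin{description}
\item[(1)] If $X$ is isomorphic to a complemented subspace of $Y$, then $M$ embeds in $N^\omega$ or in $(N^{\op})^\omega$.
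\item[(2)] If $X$ and $Y$ are isomorphic as Banach spaces, then either $M$ and $N$, or $M$ and $N^{\op}$, embed in each other's ultrapowers.
\end{description}
If $M$ and $N$ have the W$^*$BAP, both converses hold.
\end{corollary}

\begin{proof}
Every amplification of $M$ is $^*$-isomorphic to $M$. Hence $X$ has a corner completely isometric to $M$, and $M$ contains $\prod_lM_l(M)$ as a block diagonal. The identity of $M^s$ factors through this product, as in Lemma 2.15. Also $X$ is a corner of $X^s$. By Lemma 2.2, $X$ is completely isomorphic to $M^s$. Likewise $Y$ is completely isomorphic to $N^s$.

An ultraproduct of amplifications of $N\oplus N^{\op}$ is the direct sum of an ultrapower of $N$ and an ultrapower of $N^{\op}$, where one summand may be absent. Since $M$ is a factor with separable predual, $M\prec N\oplus N^{\op}$ is equivalent to the conclusion of (1). So (1) follows from Theorem 2.1.

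For (2), apply (1) in both directions. By symmetry, the only case needing comment is that $M$ embeds in $N^\omega$ while $N$ embeds in $(M^{\op})^\omega$. Then $M$ embeds in $(M^{\op})^\omega$. Taking opposites, $M^{\op}$ embeds in $M^\omega$, and therefore so does $N$.

Finally, since $M_l(M)\cong M$, the W$^*$BAP passes from $M$ to $M^s$. The converses follow from parts (1) and (3) of Theorem 2.1.
\end{proof}

Taking $N=\mathbb C$ in Theorem 2.1 gives the next corollary. Sufficiency in its last sentence is essentially Pisier's theorem \cite{P2}. The corollary shows that his embeddability hypothesis is also necessary.

\begin{corollary}
Let $W$ be a properly infinite von Neumann algebra with separable predual and model $M$. Then $W$ is isomorphic to $B(\ell_2)$ as a Banach space if and only if $M\prec_b\mathbb C$. In that case $M$ embeds in $R^\omega$. If $M^s$ has the W$^*$BAP, a trace preserving embedding in $R^\omega$ is also sufficient.\qed
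\end{corollary}

\begin{corollary}
There are McDuff factors $M_S$ with separable preduals, indexed by the subsets $S$ of $\mathbb N$, such that $M_S$ is isomorphic to a complemented subspace of $M_T$ only if $S\subset T$. In particular, no two of them are isomorphic as Banach spaces.
\end{corollary}

\begin{proof}
We combine the method of Goldbring and Hart \cite{GH} with a diagonal argument in the style of Mostowski \cite{M}. Let $\Gamma$ be a nonlocal game with question distribution $\mu$ and winning predicate $V$. Put
$$v(\Gamma,M)=\sup\sum\mu(x,y)V(x,y,a,b)\,\tau(P^x_aQ^y_b),$$
where $(P^x_a)_a$ and $(Q^y_b)_b$ run over partitions of unity by projections of $M$. This number is the same for $M$, $M^{\op}$ and $M^\omega$. It does not decrease under embeddings.

We use two known facts. First, MIP$^*$=RE \cite{JNVWY} provides an algorithm that turns a Turing machine into a game $\Gamma$, with $v(\Gamma,R)=1$ if the machine halts and $v(\Gamma,R)\le1/2$ otherwise (see \cite{GH} for this form). Second, in continuous logic $v(\Gamma,\cdot)$ is an effective uniform limit of sentences \cite{GH}, and McDuff factors have an effective list of axioms \cite{FHS}. By the completeness theorem \cite{BP}, one can therefore enumerate the finite sets of conditions of the forms $v(\Gamma,\cdot)=1$ and $v(\Gamma,\cdot)\le1/2$ that hold in no McDuff factor.

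By the recursion theorem there is a program with the following behavior. Let $\Gamma_j$ be the game attached to its own run on input $j$. On input $i$, the program searches for disjoint finite sets $I,J\subset\mathbb N$ such that no McDuff factor satisfies
$$v(\Gamma_j,\cdot)=1\ \ (j\in I),\qquad v(\Gamma_j,\cdot)\le1/2\ \ (j\in J).$$
The order of the search does not depend on $i$. On finding the first such pair, the program halts if $i\in I$ and runs forever otherwise.

If a pair were found, then $R$ would satisfy the displayed conditions, which is a contradiction. So there is no such pair. By compactness and the L\"owenheim--Skolem theorem, for each $S$ there is a McDuff factor $M_S$ with separable predual such that $v(\Gamma_j,M_S)=1$ for $j\in S$ and $v(\Gamma_j,M_S)\le1/2$ for $j\notin S$. Now apply Corollary 2.16(1).
\end{proof}

\section{Isomorphisms of Hilbert $C^*$-modules}

The necessary conditions pass to modules over $C^*$-algebras by taking second duals. Let $X,Y$ be full, countably generated Hilbert $C^*$-modules over separable $C^*$-algebras $A,B$. Write $\mathbb K$ for the compact operators on $\ell_2$. Put $N=c(B^{**})$, with its canonical trace.

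\begin{theorem}
Let $\pi$ be a nondegenerate representation of $A$ on a nonzero separable Hilbert space, and let $M$ be a model for $\pi(A)''$.
\begin{description}
\item[(1)] If $X\otimes\mathbb K$ is isomorphic to a complemented subspace of $Y\otimes\mathbb K$, then $M\prec N\oplus N^{\op}$.
\item[(2)] If $X$ is completely isomorphic to a completely complemented subspace of $Y$, then $M\prec N$.
\end{description}
\end{theorem}

\begin{proof}
By Brown's stabilization theorem \cite{B}, $X\otimes\mathbb K$ is completely isometric to $A\otimes\mathbb K$. Its second dual is therefore $(A^{**})^s$, and similarly for $Y$. The algebra $\pi(A)''$ is a summand of $A^{**}$. By Lemma 2.2(2), $M^s$ is isomorphic to a complemented subspace of $N^s$, with completely bounded maps in case (2).

Propositions 2.7 and 2.8 use separability of the target only to obtain normal maps. Hence they give uniformly bounded $(F,\varepsilon)$-homomorphisms over $N\oplus N^{\op}$ in case (1), and over $N$ in case (2). An ultraproduct of these maps is the required embedding.
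\end{proof}

Recall that a $C^*$-algebra is QWEP if it is a quotient of a $C^*$-algebra with the weak expectation property.

\begin{corollary}
Under either hypothesis of Theorem 3.1, if $B$ is QWEP then so is $A$. In particular, QWEP is invariant under Banach space isomorphisms of separable stable $C^*$-algebras.
\end{corollary}

\begin{proof}
A $C^*$-algebra is QWEP if and only if its second dual is. The property passes to opposites, products, quotients, ranges of conditional expectations, and from $W$ to $W^s$ \cite{Ki,O}. So $N\oplus N^{\op}$ and all tracial ultraproducts of its amplifications are QWEP.

By Theorem 3.1, $M$ is the range of a conditional expectation on such an ultraproduct. Thus $M$ is QWEP. The expectations in the proof of Lemma 2.2(2) show that $\pi(A)''$ is QWEP as well. Since $A$ is separable, $A^{**}$ is a product of algebras of the form $\pi(A)''$.
\end{proof}

\begin{remark}
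A complete isomorphism of $X$ onto $Y$ extends to the stabilizations, so the necessary condition in Theorem 2.1(2) holds without stabilizing. For Banach space isomorphisms, Proposition 2.7 needs arbitrarily large matrices over $M$. Our argument therefore does not treat unstabilized II$_1$ factors that are not McDuff. We also leave open whether $\prec_b$ and $\prec$ coincide without an approximation property.
\end{remark}

\end{document}
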